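# Non-uniqueness of entropy solutions for one-dimensional gas dynamics and for all genuinely nonlinear systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider any strictly hyperbolic, genuinely nonlinear system of $n\ge2$ conservation laws in one space dimension with a strictly convex entropy. We prove that every small Riemann problem whose Lax solution contains a shock has infinitely many bounded entropy solutions. For a polytropic gas the shock may have any strength. The result also holds for the full Euler system, with exact conservation of energy and all renormalized entropy inequalities. Finally, one strictly convex entropy yields compactness for no strictly hyperbolic system with $n\geq 2$, even at small amplitude. In particular, the rank-one convex hull studied by Kirchheim, Müller and Šverák is locally non-trivial.

## 1. Introduction

We study
$$\partial_tU+\partial_xf(U)=0,\qquad \partial_t\eta(U)+\partial_xq(U)\le0. \tag{1}$$
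The functions $f,\eta,q$ are smooth on an open set $\mathcal U\subset\mathbb R^n$, with $Dq=D\eta\,Df$ and $D^2\eta>0$. The matrix $Df$ has real eigenvalues $\lambda_1<\dots<\lambda_n$ and eigenvectors $r_j$. The system is *genuinely nonlinear* if $D\lambda_j\,r_j\ne0$ for all $j$.

An *entropy solution* is a function $U\in C([0,\infty);L^1_{\rm loc}(\mathbb R))$, with values in a compact subset of $\mathcal U$, that satisfies (1) in distributions. For a scalar law with strictly convex flux, the single inequality in (1) gives compactness and uniqueness [Ta, Pa, DOW]. We ask whether it does so for systems.

### Previous results

**Compactness.** DiPerna [D] proved small-amplitude compactness for the genuinely nonlinear $p$-system
$$v_t=u_x,\qquad u_t=a(v)_x,$$
using two entropies. Since many systems have only one, Kirchheim, Müller and Šverák [KMS, §7] asked about the local polyconvex and rank-one convex hulls of
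$$\mathcal K_1=\left\{\begin{pmatrix}u&v\\a(v)&u\\ua(v)&\frac12u^2+F(v)\end{pmatrix}\right\},\qquad F'=a.$$
Up to right multiplication by a rotation, this is the range, for the $p$-system, of
$$G(U)=\begin{pmatrix}U&f(U)\\ \eta(U)&q(U)\end{pmatrix}. \tag{2}$$
The rank-one convex hull $K^{rc}$ of a compact set $K$ consists of the matrices $X$ with $\varphi(X)\le\max_K\varphi$ for all rank-one convex $\varphi$.

Lorent and Peng [LP1] showed that $\mathcal K_1$ locally supports non-trivial null Lagrangian measures where $a'>0$, and none where $a'<0$. This left compactness undecided. Later work excluded, in the genuinely nonlinear case, the $T_N$ configurations that usually generate rank-one convex hulls [LP2, JT, KS, PV]. Recently Krupa [K] excluded them for every $N$, and also excluded their continuous analogues.

**Uniqueness.** Entropy solutions are unique in the small $BV$ class [BG]; see [B] for a survey. For a class of $2\times2$ systems including isentropic gas dynamics, small $BV$ solutions are unique among bounded entropy solutions with strong traces [CKV]. Non-uniqueness is known in several space dimensions [CDK, KM, KKMM], and in one dimension without a convex entropy condition [CVY].

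To our knowledge, the only earlier non-uniqueness theorem for (1) is Krupa's [K]. It is computer assisted. It concerns particular Riemann data for a $p$-system with a specially constructed pressure that is **not** genuinely nonlinear.

### New results

**Theorem 1.** *Let $n\ge2$ and let the system be genuinely nonlinear. Let $U_L,U_R$ be sufficiently close to a given state, and suppose that Lax's solution of the Riemann problem $(U_L,U_R)$ contains a shock. Then this problem has infinitely many entropy solutions, with values in any prescribed neighbourhood of the range of Lax's solution. A sequence of them converges weak-$*$ to a function that is not a weak solution.*

*There are also Lipschitz initial data of arbitrarily small total variation with infinitely many entropy solutions.*

For gas dynamics, fix $\gamma>1$ and consider
$$\rho_t+(\rho u)_x=0,\qquad(\rho u)_t+(\rho u^2+p)_x=0,\qquad \eta=\tfrac12\rho u^2+\tfrac{p}{\gamma-1},\quad q=(\eta+p)u.$$
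The *isentropic* system has $p=\rho^\gamma$ and $\eta_t+q_x\le0$. The *full* system has $p=e^S\rho^\gamma$ and $\eta_t+q_x=0$. For the full system we require
$$(\rho\,\zeta(S))_t+(\rho u\,\zeta(S))_x\ge0\quad\text{for every continuous nondecreasing }\zeta. \tag{3}$$

**Theorem 2.** *For the isentropic and the full system, every Riemann problem with positive densities and pressures whose classical solution contains a shock, of any strength, has infinitely many solutions. They are bounded, bounded away from vacuum, and continuous in time with values in $L^1_{\rm loc}$. Some Lipschitz initial data also have infinitely many such solutions.*

Vacuum-free isentropic Riemann solutions without shocks are unique among bounded entropy solutions [CC, FK]. Thus a vacuum-free isentropic Riemann solution is unique in this class **if and only if it contains no shock**. Theorem 2 also shows that the strong trace hypothesis of [CKV] cannot be removed for a polytropic gas.

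**Theorem 3.** *Let $n\ge2$; genuine nonlinearity is not assumed. Every non-empty open set $\mathcal O\subset\mathcal U$ contains a compact set $\mathcal C$ with the following properties.*

1. *$G(\mathcal C)^{rc}\not\subset G(\mathcal U)$.*
2. *There is a sequence of functions $\mathbb R^2\to\mathcal C$ satisfying (1) with equality, no subsequence of which converges in $L^1$ on any ball.*

In particular, for smooth $a$, the rank-one convex hull of $\mathcal K_1$ is non-trivial in every neighbourhood of every point where $a'>0$.

We do not claim that our solutions are vanishing viscosity limits. For $2\times2$ systems we impose only the given entropy; solutions satisfying all entropy inequalities are more regular [Tal].

### The idea

A jump of size $h$ in family $j$ produces entropy of order $\pm h^3$. This is why $G$ has no rank-one connections locally. Now let the jump travel through finer oscillations of another family $i$, with energy density $\tau_i$. A jump $[\tau_i]$ across the front adds $(\lambda_i-\lambda_j)[\tau_i]$ to the entropy balance, and this can cancel the production. The finer oscillations need the same help from still finer ones. The result is a laminate of infinite order with shrinking amplitudes, which never closes into a cycle.

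These laminates need not fill an open set of matrices, as the usual convex integration scheme [MS] requires. We instead construct Lipschitz families of them and stay exactly on those families by solving an underdetermined elliptic system. The application to Riemann data uses the fan subsolutions of [CDK], with auxiliary classical waves as in [KM].

## 2. A flexibility theorem

Write $z=(t,x)$ and $\mathbb M=\mathbb R^{N\times2}$. For a field $X$ with columns $X^1,X^2$, let $\operatorname{div}X=\partial_tX^1+\partial_xX^2$. Put $\nu_\sigma=(-\sigma,1)^T$. Then $Z\nu_\sigma=0$ if and only if $Z=a\otimes(1,\sigma)$ for some $a\in\mathbb R^N$. A jump from $X_-$ to $X_+$ across $x=\sigma t$ contributes $(X_+-X_-)\nu_\sigma$, times a positive measure on that line, to the divergence.

Let $H\subset\mathbb R^d$ be a subspace. Near a point $U_*\in\mathbb R^d$, let $G$, $r_j$, $\lambda_j$ $(1\le j\le m)$ be smooth maps into $\mathbb M$, $H$, $\mathbb R$ respectively. For $w=(U,\tau)\in\mathbb R^{d+m}$ define
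$$B_j=D^2G[r_j,r_j],\qquad \Phi(w)=G(U)+\sum_j\tau_jB_j(U),\qquad L=D\Phi(U_*,0),\qquad\mathcal V=H\times\mathbb R^m.$$
We assume:

* **(H1)** $\big(DG(U)r_j(U)\big)\nu_{\lambda_j(U)}=0$ for all $U$ and $j$.
* **(H2)** For every $\xi\in\mathbb C^2\setminus\{0\}$, the map $\mathcal A(\xi):v\mapsto(Lv)\xi$ sends the complexification of $\mathcal V$ onto $\mathbb C^N$.

**Theorem 4.** *Assume (H1) and (H2). Fix $c\in(0,\infty)^m$ and $\sigma_1<\sigma_2$. If $\kappa>0$ is small enough, and then $\delta>0$ is small enough, there is a map $\bar X$ on the ball $B_\kappa(U_*)$ of the form*
$$\bar X=G+\delta^4\sum_jc_jB_j+\bar E,\qquad|\bar E|\le\delta^5,\quad\operatorname{Lip}\bar E\le\delta^4, \tag{4}$$
*with the following properties. Let $\bar U\in B_\kappa(U_*)$ and $\mathcal C=\overline{B_{3\kappa}(U_*)}\cap(\bar U+H)$.*

1. *$\bar X(\bar U)\in G(\mathcal C)^{rc}$.*
2. *Let $\Omega$ be $\mathbb R^2$ or a wedge $\{t>0,\ \sigma t<x<\sigma_2t\}$ with $\sigma\le\sigma_1$. There are functions $U^\epsilon\in C(\mathbb R;L^1_{\rm loc}(\mathbb R))$ with values in $\mathcal C$ such that the fields*
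$$Y^\epsilon=\big(G(U^\epsilon)-\bar X(\bar U)\big)\mathbf 1_\Omega$$
*are divergence free on $\mathbb R^2$ and tend to $0$ weak-$*$ as $\epsilon\to0$.*

We prove this in Sections 3–5. First we check the hypotheses for (1).

**Lemma 5.** *Let $G$ be given by (2), with $n\ge2$. Take $d=m=n$, $N=n+1$, $H=\mathbb R^n$, and normalize $D^2\eta[r_j,r_j]=1$. Then (H1) holds. If all fields are genuinely nonlinear at $U_*$, then (H2) holds.*

*Proof.* We have $DG\,r_j=(r_j,D\eta\,r_j)\otimes(1,\lambda_j)$, which gives (H1). Let $b_j=D^2f[r_j,r_j]$, and let $\omega$ be the row vector $(-D\eta,1)$. The identity $Dq=D\eta\,Df$ and its derivative give
$$B_j=\begin{pmatrix}0&b_j\\1&\lambda_j+D\eta\,b_j\end{pmatrix},\qquad\omega\,DG=0,\qquad\omega B_j=(1,\lambda_j). \tag{5}$$
So, after a row operation, $\mathcal A(\xi_0,\xi_1)$ is the map
$$(\dot U,\tau)\mapsto\Big((\xi_0+\xi_1Df)\dot U+\xi_1\sum_j\tau_jb_j,\ \ \sum_j(\xi_0+\xi_1\lambda_j)\tau_j\Big).$$
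It is onto if none of the numbers $\xi_0+\xi_1\lambda_j$ vanishes.

Otherwise exactly one vanishes, say for $j=i$, and $\xi_1\ne0$. Let $l_i$ be the left eigenvector with $l_ir_i=1$. Then $l_ib_i=D\lambda_i\,r_i\ne0$. Prescribe the last component using some $\tau_j$ with $j\ne i$; this is where $n\ge2$ is needed. Next prescribe the $l_i$-component of the first block using $\tau_i$. Finally prescribe its other components using $\dot U$. ∎

In this setting the first column $(U',\eta')$ of $\bar X(\bar U)$ satisfies $\eta'-\eta(U')=\delta^4\sum_jc_j+O(\delta^5)$. Hence, for small $\delta$,
$$\bar X(\bar U)\notin G(\mathcal U). \tag{6}$$

## 3. A linear solution operator supported in a cone

Let $\Gamma=\{t\ge0,\ \sigma_1t\le x\le\sigma_2t\}$. The next lemma follows K. T. Smith's method [Sm].

**Lemma 6.** *There is a bounded linear operator $\mathcal I:L^{10}(\mathbb R^2;\mathbb M)\to L^{10}(\mathbb R^2;\mathcal V)$, commuting with translations, such that*
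$$\operatorname{div}(L\,\mathcal IY)=\operatorname{div}Y.$$
*If $A$ is compact and $Y$ vanishes outside $A+\Gamma$, then so does $\mathcal IY$.*

*Proof.* By (H2), the $N\times N$ minors of $\mathcal A(\xi)$ have no common complex zero except $0$. By the Nullstellensatz, their ideal contains all monomials of some degree $M$. Cramer's rule then gives real polynomial matrices $P_\alpha$, homogeneous of degree $M-1$, with
$$\mathcal A(\xi)P_\alpha(\xi)=\xi^\alpha I\qquad(|\alpha|=M).$$

Choose $\psi\in C^\infty(S^1)$ supported in $\Gamma$, with integral $1$. For a test function $\varphi$ and $e\in S^1$,
$$\varphi(z)=\frac1{(M-1)!}\int_0^\infty r^{M-1}\big((e\cdot\nabla)^M\varphi\big)(z-re)\,dr.$$
Averaging against $\psi$ gives
$$\varphi=\sum_{|\alpha|=M}\partial^\alpha K_\alpha*\varphi,\qquad K_\alpha(z)=\frac M{\alpha!}\,\frac{z^\alpha}{|z|^2}\,\psi\Big(\frac z{|z|}\Big).$$
For $Y\in C_c^\infty$, set $\mathcal IY=\sum_\alpha P_\alpha(\partial)\operatorname{div}(K_\alpha*Y)$. Then $\operatorname{div}(L\,\mathcal IY)=\mathcal A(\partial)\mathcal IY=\operatorname{div}Y$.

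The kernel of $\mathcal I$ is a homogeneous distribution of degree $-2$, smooth away from $0$. Its Fourier transform is therefore homogeneous of degree $0$ and smooth away from $0$. By Mikhlin's theorem, $\mathcal I$ extends boundedly to $L^{10}$; see [H, §§7.1, 7.9]. The kernel is supported in $\Gamma$, and $\Gamma+\Gamma=\Gamma$. This gives the support property. ∎

Fix $\epsilon_0>0$ with $\epsilon_0\|\mathcal I\|\le\frac12$.

## 4. Lipschitz families of infinite laminates

In this section, constants $C$ are independent of $\kappa$, $\delta$ and the level $k\ge0$. We choose $\kappa$ small first and $\delta$ small afterwards.

Compose $\Phi-L$ with the nearest-point projection onto the closed ball of radius $4\kappa$ about $(U_*,0)$. This extends $\Phi$ from that ball to $\mathbb R^{d+m}$, with $\operatorname{Lip}(\Phi-L)\le C\kappa$. We keep the name $\Phi$. All Taylor expansions below take place inside the ball.

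Let $\delta_k=10^{-k}\delta$ and $\theta=10^{-4m}$. Let $j(k)$ run cyclically through $1,\dots,m$. Put $\tau^0=\delta^4c$, and obtain $\tau^{k+1}$ from $\tau^k$ by multiplying entry $j(k)$ by $\theta$. Then $C^{-1}\delta_k^4\le\tau_i^k\le C\delta_k^4$. Define
$$\mathcal D_k=\Big\{(U,\tau):\ |U-U_*|\le(3-2^{-k})\kappa,\quad|\tau_i/\tau_i^k-1|\le\tfrac12-2^{-k-2}\ \text{for all }i\Big\},$$
$$\|(U,\tau)\|_k=\big(\delta_k^6|U|^2+|\tau|^2\big)^{1/2}.$$
Note that $\|w\|_{k+1}\le\|w\|_k\le|w|\le\delta_k^{-3}\|w\|_k$.

We write $\operatorname{Lip}_k$ for Lipschitz constants computed with $\|\cdot\|_k$ on the $w$-space, whether it is the domain or the target, and with Euclidean norms on other spaces. The nearest-point projection $\Pi_k$ onto the product set $\mathcal D_k$ has $\operatorname{Lip}_k\Pi_k\le1$.

**Lemma 7.** *For $k\ge0$ and $s\in[-1,1]$ there are maps $\Psi_{k,s}:\mathbb R^{d+m}\to\mathbb M$, bijections $T_{k,s}$ of $\mathbb R^{d+m}$, and Lipschitz maps $Z_k:\mathcal D_k\to\mathbb M$ with the following properties.*

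**(a)** *For each $k$, the maps $\Psi_{k,s}(w)$, $T_{k,s}w$ and $T_{k,s}^{-1}w$ are globally Lipschitz in $(s,w)$.*

**(b)** *$\Psi_{k,\pm1}=\Psi_{k+1,0}$, and*
$$|\Psi_{k,s}-\Phi|\le\delta_k^5,\qquad\operatorname{Lip}_k(\Psi_{k,0}-\Phi)\le\delta_k,\qquad\operatorname{Lip}(\Psi_{k,s}-L)\le\epsilon_0.$$

**(c)** *$T_{k,0}=\mathrm{id}$, and*
$$T_{k,s}w-w\in\mathcal V,\qquad|T_{k,s}w-w|\le C\delta_k^2,\qquad T_{k,\pm1}(\mathcal D_k)\subset\operatorname{int}\mathcal D_{k+1}.$$

**(d)** *For $w=(U,\tau)\in\mathcal D_k$,*
$$\Psi_{k,s}(T_{k,s}w)=\Psi_{k,0}(w)+sZ_k(w),\qquad Z_k(w)\,\nu_{\lambda_{j(k)}(U)}=0.$$

*Proof.* We use a graph transform, as in Hadamard's construction of invariant manifolds. Let
$$\mathcal E_k=\{E:\mathbb R^{d+m}\to\mathbb M:\ |E|\le\delta_k^5,\ \operatorname{Lip}_kE\le\delta_k\}.$$
This set is compact for locally uniform convergence. In Steps 1–4, fix $k$ and $E\in\mathcal E_{k+1}$, and write $j=j(k)$ and $\Psi=\Phi+E$.

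**Step 1: approximate splitting.** On $\mathcal D_k$ let $h=\sqrt{2(1-\theta)\tau_j}$, so that $h\le C\delta_k^2$ and $|\partial_\tau h|\le C\delta_k^{-2}$. Put
$$T_s^0w=\big(U+shr_j(U),\ \tau-\tfrac12s^2h^2e_j\big)=\Lambda_sw+s(hr_j,0).$$
The linear map $\Lambda_s$ multiplies $\tau_j$ by $1-s^2(1-\theta)\in[\theta,1]$ and fixes the other coordinates. Also $\operatorname{Lip}_k(hr_j,0)\le C\delta_k$.

Define $R_s$ by
$$\Phi(T_s^0w+sv)=\Phi(w)+s\big[h\,DG(U)r_j(U)+D\Phi(w)v\big]+R_s(w,v). \tag{7}$$
We claim that, for $|v|\le C_1\delta_k^5$ with any fixed $C_1$,
$$|R_s|\le C\delta_k^6,\qquad\operatorname{Lip}_kR_s(\cdot,v)\le C\delta_k^2,\qquad|\partial_vR_s|\le C\delta_k^2. \tag{8}$$

Take $v=0$ first, and put $\alpha=sh$. The term $\frac12\alpha^2B_j$ in the expansion of $G(U+\alpha r_j)$ is cancelled by the decrease of $\tau_j$. Hence
$$R_s(w,0)=\alpha^3g_0(U,\alpha)+\alpha\sum_i\tau_ig_i(U,\alpha)$$
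with smooth $g_i$. This expression and its $U$-derivative are $O(\delta_k^6)$. Its total $\tau$-derivative is $O(\delta_k^2)$.

In general,
$$R_s(w,v)-R_s(w,0)=s\int_0^1\big[D\Phi(T_s^0w+\mu sv)-D\Phi(w)\big]v\,d\mu.$$
The bracket is $O(\delta_k^2)$ and has $\operatorname{Lip}_k\le C\delta_k^{-3}$ in $w$. This proves the first two bounds in (8). The third follows by differentiating (7) in $v$.

**Step 2: exact splitting.** Write $\nu(U)=\nu_{\lambda_j(U)}$. By (H2) there is a linear map $P:\mathbb R^N\to\mathcal V$, depending only on $j$, with $(LPy)\nu(U_*)=y$. For $w\in\mathcal D_k$ consider
$$\mathcal F(w,y)=\tfrac12\big[\Psi(T_1^0w+Py)-\Psi(T_{-1}^0w-Py)\big]\nu(U).$$
The map $y\mapsto\mathcal F(w,y)-y$ has Lipschitz constant at most $C(\kappa+\delta)\le\frac12$. So $\mathcal F(w,\cdot)$ has a unique zero $y(w)$, and
$$|y(w)-y|\le2|\mathcal F(w,y)|\qquad\text{for all }y. \tag{9}$$
By (H1), (7), and (8) with $v=0$, we have $|\mathcal F(w,0)|\le C\delta_k^5$. Thus $|y(w)|\le C\delta_k^5$.

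For fixed $y$ of this size, (H1) and (7) give
$$\mathcal F(w,y)=\Big\{D\Phi(w)Py+\tfrac12(R_1-R_{-1})(w,Py)+\tfrac12\big[E(T_1^0w+Py)-E(T_{-1}^0w-Py)\big]\Big\}\nu(U).$$
The expression in braces is $O(\delta_k^5)$ and has $\operatorname{Lip}_k\le C\delta_k$ in $w$. Also $\operatorname{Lip}_k\nu\le C\delta_k^{-3}$. Hence $\operatorname{Lip}_k\mathcal F(\cdot,y)\le C\delta_k$, and (9) yields $\operatorname{Lip}_ky\le C\delta_k$.

**Step 3: the maps $T_s$.** On all of $\mathbb R^{d+m}$ define
$$T_s=\big[\mathrm{id}+(\Lambda_s-\mathrm{id})\Pi_k\big]+s\big[(hr_j,0)+Py\big]\circ\Pi_k.$$
On $\mathcal D_k$ this equals $T_s^0+sPy$.

The first bracket changes only $\tau_j$, by a piecewise affine function with slopes in $[\theta,1]$. The second term has $\operatorname{Lip}_k\le C\delta_k$. So, for small $\delta$, $T_s$ is a bijection with
$$\operatorname{Lip}_kT_s\le2,\qquad\operatorname{Lip}_kT_s^{-1}\le2/\theta.$$
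It is Lipschitz in $s$ uniformly in $w$, and hence so is its inverse.

The first three assertions in (c) are now clear. For the last, note that on $\mathcal D_k$ the map $\Lambda_{\pm1}$ turns the ratios $\tau_i/\tau_i^k$ into the same ratios relative to $\tau^{k+1}$. The remaining term changes these ratios by at most $C\delta_k<2^{-k-3}$. It changes $U$ by at most $C\delta_k^2<2^{-k-1}\kappa$.

**Step 4: the graph transform.** On $\mathcal D_k$ put
$$\Xi_s=\tfrac{1+s}2\,\Psi\circ T_1+\tfrac{1-s}2\,\Psi\circ T_{-1}-\Psi\circ T_s.$$
Then $\Xi_{\pm1}=0$. Insert (7) with $v=Py(w)$. The terms affine in $s$ cancel, leaving only the terms with $R$ and $E$. By (8), for small $\delta$,
$$|\Xi_s|\le C\delta_k^6+2\delta_{k+1}^5\le\tfrac12\delta_k^5,\qquad\operatorname{Lip}_k\Xi_s\le C\delta_k^2+4\delta_{k+1}\le\tfrac12\delta_k. \tag{10}$$
Therefore $\mathcal R_kE:=E+\Xi_0\circ\Pi_k$ belongs to $\mathcal E_k$. By (9), the function $y$ depends continuously on $E$. So $\mathcal R_k:\mathcal E_{k+1}\to\mathcal E_k$ is continuous.

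**Step 5: all levels at once.** For each $K$, the sequences in $\prod_k\mathcal E_k$ with $E_k=\mathcal R_kE_{k+1}$ for $k<K$ form a non-empty compact set. These sets are nested. Hence some sequence satisfies the relation for every $k$.

Let $T_{k,s}$ and $\Xi_{k,s}$ be the maps constructed from $E_{k+1}$, and define
$$\Psi_{k,s}=\Phi+E_{k+1}+\Xi_{k,s}\circ\Pi_k\circ T_{k,s}^{-1}.$$
Then $\Psi_{k,0}=\Phi+E_k$ and $\Psi_{k,\pm1}=\Phi+E_{k+1}$. By (10), $|\Psi_{k,s}-\Phi|\le\delta_k^5$ and $\operatorname{Lip}(\Psi_{k,s}-L)\le C(\kappa+\delta)\le\epsilon_0$. This proves (b). Property (a) follows from Step 3 and the formula for $\Xi_s$.

The definition of $\Xi_s$ gives the first identity in (d), with
$$Z_k=\tfrac12\big(\Psi_{k+1,0}\circ T_{k,1}-\Psi_{k+1,0}\circ T_{k,-1}\big).$$
The second identity is $\mathcal F(w,y(w))=0$. ∎

**Proof of Theorem 4(1).** Define $\bar X(U)=\Psi_{0,0}(U,\tau^0)$. Then (4) follows from (b). Put $\bar w=(\bar U,\tau^0)\in\operatorname{int}\mathcal D_0$.

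By (b) and (d), for $w\in\mathcal D_k$ the matrix $\Psi_{k,0}(w)$ is the midpoint of the two matrices $\Psi_{k+1,0}(T_{k,\pm1}w)$. Their difference has rank at most one. By (c) and induction, every rank-one convex $\varphi$ satisfies
$$\varphi(\bar X(\bar U))\le\max\{\varphi(\Psi_{k,0}(w)):w\in\mathcal D_k\cap(\bar w+\mathcal V)\}.$$
The matrices on the right are within $C\delta_k^4$ of $G(\mathcal C)$. Since $\varphi$ is continuous, we may let $k\to\infty$. ∎

## 5. Convex integration on the families

Form a metric graph $\mathbb G$ from $\mathbb N_0\times[-1,1]$ by identifying $(k,1)$ and $(k,-1)$ with $(k+1,0)$. It is a chain of circles, with the path metric. Each point has a unique representative $(k,s)$ with $|s|<1$; we call $k$ its *level*.

By Lemma 7(a,b), the formula $\Psi((k,s),w)=\Psi_{k,s}(w)$ defines a map on $\mathbb G\times\mathbb R^{d+m}$. It is globally Lipschitz when restricted to finitely many levels.

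A *subsolution* is a pair of continuous maps $\pi:\mathbb R^2\to\mathbb G$ and $w:\mathbb R^2\to\mathbb R^{d+m}$ with the following properties. Here $\pi(z)=(k(z),s(z))$ with $|s(z)|<1$.

* **(S1)** $\pi$ is Lipschitz and equals $(0,0)$ outside a compact subset of $\Omega$. The level $k$ is locally constant off a finite union $\Sigma$ of lines of the form $x=\lambda t+x_0$.
* **(S2)** $w-\bar w\in W^{1,10}(\mathbb R^2;\mathcal V)$, and it vanishes outside $\Omega$.
* **(S3)** For some $\mu>0$ and all $z$, the ball of radius $\mu$ about $w^\flat(z):=T_{k(z),s(z)}^{-1}w(z)$ lies in $\mathcal D_{k(z)}$.
* **(S4)** The field $X=\Psi(\pi,w)$ is divergence free.

The constant pair $((0,0),\bar w)$ is a subsolution, with $X=\bar X(\bar U)$.

For a Borel set $A\subset\mathbb R^2$ write $|A|_*=\sup_t|\{x:(t,x)\in A\}|$. Put $O_i=\Omega\cap\{|t|+|x|<i\}$.

**Lemma 8.** *Given a subsolution $(\pi,w)$, an integer $i\geq1$ and $\epsilon>0$, there is a subsolution $(\tilde\pi,\tilde w)$ such that*
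$$|\{z\in O_i:\tilde k(z)\ne k(z)+1\}|_*\le\epsilon, \tag{11}$$
$$|\tilde w(z)-w(z)|\le C\delta_{k(z)}^2+\epsilon\quad\text{for all }z, \tag{12}$$
$$\Big|\int(\tilde X-X)\varphi\Big|\le\epsilon\|\varphi\|_{W^{1,1}}\quad\text{for all }\varphi\in C_c^\infty(\mathbb R^2). \tag{13}$$
*The constant $C$ does not depend on the subsolution, on $i$, or on $\epsilon$.*

*Proof.* Use nested dyadic grids of closed squares with sides parallel to the lines $x=\pm t$. Let $A$ be the union of the squares of one grid that lie in $O_i\setminus\Sigma$. The set $O_i\setminus A$ lies close to finitely many lines, none of the form $t=\text{const}$. So we can fix the grid fine enough that $|O_i\setminus A|_*\le\epsilon/2$.

Subdivide $A$ into dyadic squares $Q$ of side $\ell$, with centres $z_Q$. On each $Q$ the level $k$ is constant, and $s$ is Lipschitz with constant at most $\operatorname{Lip}\pi$. We will fix a small $\beta>0$ and then let $\ell\to0$. Constants $C'$ may depend on everything except $\ell$ and $Q$.

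**Step 1: oscillation along the segments.** Choose cutoffs $\chi_Q\in C_c^\infty(\operatorname{int}Q;[0,1])$ by rescaling one function, so that $\{\chi_Q=1\}$ is the concentric square of side $(1-\beta)\ell$.

Let $g_Q$ be the truncation to $[-1,1]$ of $\frac4\beta\operatorname{dist}(\cdot,\mathbb Z)+\text{const}$. Choose the constant so that $g_Q$ has mean $s_Q=s(z_Q)$. Then $|g_Q|=1$ outside a fraction at most $\beta$ of each period.

By Lemma 7(d), $Z_k(w^\flat(z_Q))=a_Q\otimes(1,\sigma_Q)$, with $a_Q$ and $\sigma_Q$ bounded. On $Q$ define
$$\vartheta_Q=\ell^{-2}(x-\sigma_Qt),\qquad s'=(1-\chi_Q)s+\chi_Q\,g_Q(\vartheta_Q),\qquad\tilde\pi=(k,s'),\qquad w'=T_{k,s'}w^\flat.$$
Outside $A$ let $(\tilde\pi,w')=(\pi,w)$. Nothing changes near the boundaries of the squares. Thus $w'$ satisfies (S2), and
$$\operatorname{Lip}\tilde\pi+\|\nabla w'\|_{10}\le C'\ell^{-2},\qquad|w'-w|\le C\delta_k^2. \tag{14}$$

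The new level is $k+1$ where $\chi_Q=1$ and $|g_Q(\vartheta_Q)|=1$, and is $k$ elsewhere. So $\tilde\pi$ satisfies (S1). A line $t=\text{const}$ meets at most $Ci/\ell$ squares. In each of them, the part of the line where the level is unchanged has length at most $C\beta\ell$. We fix $\beta$ so small that (11) holds.

**Step 2: the divergence error is small.** By Lemma 7(d), the field $X'=\Psi(\tilde\pi,w')$ satisfies
$$X'-X=\chi_Q\big(g_Q(\vartheta_Q)-s\big)Z_k(w^\flat)\quad\text{on }Q.$$
Let $\hat g_Q$ be the periodic primitive of $g_Q-s_Q$ with $\hat g_Q(0)=0$. Put
$$\phi=\ell^2\sum_Q\chi_Q\,\hat g_Q(\vartheta_Q)\,a_Q,\qquad J=(\partial_x\phi,-\partial_t\phi).$$
Then $\operatorname{div}J=0$, and on $Q$
$$J=\chi_Q\big(g_Q(\vartheta_Q)-s_Q\big)Z_k(w^\flat(z_Q))+O(\ell).$$
By Morrey's inequality, $w$ is Hölder continuous with exponent $4/5$. So $w^\flat$ oscillates by at most $C'\ell^{4/5}$ on each square. Hence $R=X'-X-J$ is supported in $A$ and satisfies
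$$\|R\|_\infty\le C'\ell^{4/5},\qquad\|\nabla R\|_{10}\le C'\ell^{-2}. \tag{15}$$

**Step 3: exact correction.** Put
$$\mathcal N(z,v)=\Psi(\tilde\pi(z),w'(z)+v)-\Psi(\tilde\pi(z),w'(z))-Lv.$$
This vanishes at $v=0$ and is $\epsilon_0$-Lipschitz in $v$. Consider the closed subspace of $L^{10}(\mathbb R^2;\mathcal V)$ of functions vanishing outside $A+\Gamma$. By Lemma 6 and the contraction principle, it contains a solution of
$$v=-\mathcal I\big[R+\mathcal N(\cdot,v)\big], \tag{16}$$
and $\|v\|_{10}\le C'\ell^{4/5}$. Let $\tilde w=w'+v$. Then
$$\operatorname{div}\Psi(\tilde\pi,\tilde w)=\operatorname{div}\big(X'+Lv+\mathcal N(\cdot,v)\big)=\operatorname{div}(X'-R)=\operatorname{div}(X+J)=0.$$

**Step 4: the correction is uniformly small.** For $z'\in\mathbb R^2$ write $\Delta u=u(\cdot+z')-u$. Only finitely many levels occur, independently of $\ell$. Therefore
$$|\Delta[\mathcal N(\cdot,v)]|\le\epsilon_0|\Delta v|+C'\big(\operatorname{dist}(\tilde\pi(\cdot+z'),\tilde\pi)+|\Delta w'|\big).$$
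Apply $\Delta$ to (16). The operator $\mathcal I$ commutes with $\Delta$, and $\tilde\pi$ is constant outside a fixed compact set. So (14) and (15) give
$$\|\Delta v\|_{10}\le\tfrac12\|\Delta v\|_{10}+C'\ell^{-2}|z'|.$$
Thus $v\in W^{1,10}$ and $\|\nabla v\|_{10}\le C'\ell^{-2}$. By the Gagliardo–Nirenberg inequality,
$$\|v\|_\infty\le C\|v\|_{10}^{4/5}\|\nabla v\|_{10}^{1/5}\le C'\ell^{16/25-2/5}=C'\ell^{6/25}.$$

**Step 5: conclusion.** Since $A+\Gamma\subset\Omega$, the function $\tilde w$ satisfies (S2).

The pair $(\tilde\pi,w')$ satisfies (S3) with a margin independent of $\ell$. Indeed, where the level is unchanged, so is $w^\flat$. Where it increases, the new $w^\flat$ lies in $T_{k,\pm1}(\mathcal D_k)$, a compact subset of $\operatorname{int}\mathcal D_{k+1}$. By Lemma 7(a), adding $v$ preserves (S3) for small $\ell$.

Estimate (12) follows from (14). Finally, $\tilde X-X=J+R+O(\|v\|_\infty)$ and $\|\phi\|_\infty\le C'\ell^2$. Integrating the term $J$ by parts gives (13) for small $\ell$. ∎

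**Proof of Theorem 4(2).** Start from the constant subsolution. Obtain $(\pi_i,w_i)$ from $(\pi_{i-1},w_{i-1})$ by Lemma 8, with parameters $i$ and $2^{-i}\epsilon$. Let $N_i$ be the exceptional set in (11). By (S3) and Lemma 7, the functions $w_i$ and $X_i$ are uniformly bounded.

On $O_I\setminus\bigcup_{i>I}N_i$ we have $k_i\ge i-I$ for $i\geq I$. By (12), $w_i$ converges uniformly there. The omitted part of $O_I$ has $|\cdot|_*\le2^{-I}\epsilon$, and $w_i=\bar w$ outside $\Omega$. Hence $w_i$ converges almost everywhere, and also in $L^1_{\rm loc}(\mathbb R)$ locally uniformly in $t$. The $U$-component $U^\epsilon$ of the limit therefore lies in $C(\mathbb R;L^1_{\rm loc})$.

Almost everywhere in $\Omega$ we have $k_i\to\infty$. By (S2), (S3) and Lemma 7(b,c), at such points
$$w_i\to(U^\epsilon,0),\qquad U^\epsilon\in\mathcal C,\qquad X_i\to G(U^\epsilon).$$
Thus $X_i-\bar X(\bar U)\to Y^\epsilon$ boundedly almost everywhere, and $\operatorname{div}Y^\epsilon=0$. Summing (13) gives $|\int Y^\epsilon\varphi|\le\epsilon\|\varphi\|_{W^{1,1}}$. Since the $Y^\epsilon$ are uniformly bounded, they tend to $0$ weak-$*$. ∎

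## 6. Proofs of the main theorems

### Proof of Theorem 3

We may assume that $\mathcal O$ is a small ball.

Suppose first that some $D\lambda_j\,r_j$ vanishes on a non-empty open subset of $\mathcal O$. Along a short integral curve of $r_j$ in that subset, $\lambda_j$ is a constant $\sigma$. By (H1), the endpoints $U_\pm$ of the curve satisfy $(G(U_+)-G(U_-))\nu_\sigma=0$. Take $\mathcal C=\{U_\pm\}$ and $\bar X=\frac12(G(U_+)+G(U_-))$. Then $\bar X\in G(\mathcal C)^{rc}$, and $\bar X\notin G(\mathcal U)$ by strict convexity of $\eta$. Alternating $U_\pm$ on thin equal strips parallel to $x=\sigma t$ gives functions $U^\epsilon$ with $\operatorname{div}G(U^\epsilon)=0$ and $G(U^\epsilon)\overset*\rightharpoonup\bar X$.

Otherwise each set $\{D\lambda_j\,r_j\ne0\}$ is open and dense in $\mathcal O$. So all fields are genuinely nonlinear at some $U_*\in\mathcal O$. Lemma 5, Theorem 4 with $\Omega=\mathbb R^2$, and (6) then provide $\mathcal C$, $\bar X$ and $U^\epsilon$ with the same properties.

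In both cases, strong convergence of a subsequence on a ball would force $\bar X\in G(\mathcal C)$. ∎

### Classical facts about the Riemann problem

The following facts hold for small data in Theorem 1, and for all vacuum-free Riemann solutions in Theorem 2; see [Da, Chs. 8–9] and [S, Chs. 17–18]. In Theorem 2, a classical solution containing a shock has no vacuum.

The classical solution consists of one wave of each family, and the waves are separated by open sectors. Its constant states are
$$U_0=U_L,\qquad U_l=\mathcal W_l(\alpha_l,U_{l-1})\quad(1\le l\le n).$$
In a genuinely nonlinear family, $\alpha_l<0$ gives a shock and $\alpha_l>0$ a rarefaction. The state $U_l$ and the extreme speeds of the $l$-th wave depend continuously on $(\alpha_l,U_{l-1})$; a trivial wave is assigned its characteristic speed. Shocks satisfy the Lax inequalities and the entropy inequality strictly. Finally, the map $\mathcal W:\alpha\mapsto U_n$ is injective near the vector $\bar\alpha$ with $\mathcal W(\bar\alpha)=U_R$.

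### Proof of Theorems 1 and 2 for Riemann data

We first treat system (1), which includes isentropic gas dynamics.

**Step 1: choice of parameters.** After reflecting $x$ if necessary, the shock belongs to a family $i<n$. For $\alpha$ near $\bar\alpha$, denote its states and speed by $U_\pm(\alpha)$ and $\sigma(\alpha)$. Put $U_*=U_+(\bar\alpha)$. Choose $\sigma_1,\sigma_2$ with
$$\lambda_i(U_*)<\sigma(\bar\alpha)<\sigma_1<\sigma_2<\lambda_{i+1}(U_*),$$
and with $\sigma_2$ below all speeds of the next wave. Choose $c\in(0,\infty)^n$ close to $e_n$, so that at $U_*$
$$\sum_jc_j(\lambda_j-\sigma_2)>0,\qquad\sum_jc_jb_j\ne0. \tag{17}$$
This is possible because $\lambda_n>\sigma_2$ and $b_n\ne0$.

Apply Theorem 4, with $\kappa$ so small that (17) holds on $\overline{B_\kappa(U_*)}$. Then fix a small closed ball $\mathcal B$ about $\bar\alpha$ on which $\mathcal W$ is injective, $U_+(\alpha)\in B_{\kappa/2}(U_*)$, and all the strict inequalities above persist. The estimates below are uniform in $\alpha\in\mathcal B$ as $\delta\to0$.

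**Step 2: inserting a wedge.** Let a prime denote the first $n$ components of a vector. With $\sigma=\sigma(\alpha)$ and $U_\pm=U_\pm(\alpha)$, solve
$$\big(\bar X(\hat U)\nu_\sigma\big)'=\big(G(U_+)\nu_\sigma\big)',\qquad\big(G(U^\sharp)\nu_{\sigma_2}\big)'=\big(\bar X(\hat U)\nu_{\sigma_2}\big)' \tag{18}$$
first for $\hat U$ and then for $U^\sharp$. The matrices $Df(U_+)-\sigma$ and $Df(U_+)-\sigma_2$ are invertible. By (4), $\bar X-G$ has supremum and Lipschitz constant $O(\delta^4)$. The contraction principle therefore gives solutions, continuous in $\alpha$, with
$$\hat U,\ U^\sharp=U_++O(\delta^4).$$

Replace the shock by the three matrices $G(U_-)$, $\bar X(\hat U)$, $G(U^\sharp)$, separated by fronts of speeds $\sigma$ and $\sigma_2$. By (18) and the Rankine–Hugoniot conditions for the shock, the first $n$ rows are divergence free across both fronts.

At the first front, the entropy production differs by $O(\delta^4)$ from that of the shock, so it is negative. At the second front it equals, by (18), (4) and (5),
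$$\omega(\hat U)\big(G(U^\sharp)-\bar X(\hat U)\big)\nu_{\sigma_2}=-\delta^4\sum_jc_j\big(\lambda_j(\hat U)-\sigma_2\big)+O(\delta^5). \tag{19}$$
This is negative by (17).

**Step 3: matching the data.** Continue from $U^\sharp$ with classical waves of parameters $\alpha_{i+1},\dots,\alpha_n$. Their speeds exceed $\sigma_2$. Call the final state $\mathcal W^\delta(\alpha)$.

The maps $\mathcal W^\delta$ are continuous and converge uniformly to $\mathcal W$ on $\mathcal B$. Since $\mathcal W$ is continuous and injective, its Brouwer degree at $U_R$ is $\pm1$. So for small $\delta$ there is $\alpha\in\mathcal B$ with $\mathcal W^\delta(\alpha)=U_R$. Fix such $\delta$ and $\alpha$.

We now have a self-similar field $X^0$ on $\{t>0\}$. It equals $\bar X(\hat U)$ in $\Omega=\{t>0,\ \sigma t<x<\sigma_2t\}$, and has the form $G(U^0)$ elsewhere. The first $n$ components of $\operatorname{div}X^0$ vanish, and the last is nonpositive.

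**Step 4: filling the wedge.** Take $U^\epsilon$ from Theorem 4(2), with $\bar U=\hat U$. Define $V^\epsilon=U^\epsilon$ in $\Omega$ and $V^\epsilon=U^0$ outside. Then
$$G(V^\epsilon)=X^0+Y^\epsilon,$$
so $V^\epsilon$ satisfies (1). It is bounded and continuous in time with values in $L^1_{\rm loc}$. It equals $U_L$ for $x<-Ct$ and $U_R$ for $x>Ct$, so it attains the Riemann data. Its values are as close as we wish to the range of the classical solution if $\kappa$, $\mathcal B$ and $\delta$ are small.

In $\Omega$ we have $G(V^\epsilon)\overset*\rightharpoonup\bar X(\hat U)\notin G(\mathcal C)$. Hence infinitely many of the $V^\epsilon$ are distinct.

Let $V$ be their weak-$*$ limit. By (4) and (5), the weak-$*$ limit of $f(V^\epsilon)$ is $f(V)+b\mathbf 1_\Omega$, where
$$b=\delta^4\sum_jc_jb_j(\hat U)+O(\delta^5)\ne0.$$
Thus $\partial_tV+\partial_xf(V)=-b\,\partial_x\mathbf 1_\Omega\ne0$.

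**Step 5: the full Euler system.** Use the variables $U=(\rho,\rho u,S)$, and put
$$G(U)=\begin{pmatrix}\rho&\rho u\\ \rho u&\rho u^2+p\\ \eta&q\end{pmatrix},\qquad H=\mathbb R^2\times\{0\},\qquad m=2.$$
For fixed $S$, this is the matrix (2) of a genuinely nonlinear isentropic system. Let $r_1,r_2\in H$ and $\lambda_{1,2}=u\mp\sqrt{\gamma p/\rho}$ be its normalized eigenvectors and its eigenvalues. By Lemma 5, (H1) and (H2) hold. The solutions given by Theorem 4 have constant $S$, and $\bar X(\bar U)\notin G(\mathcal C)$ by (6).

By reflection, assume that the shock is a $1$-shock. Choose $\sigma_1,\sigma_2$ with
$$\sigma(\bar\alpha)<\sigma_1<\sigma_2<u_*,$$
and choose $c$ satisfying the first condition in (17). Solve (18) for **all three** components. This is possible because neither $\sigma$ nor $\sigma_2$ is a characteristic speed of the full system at $U_+$. Steps 3 and 4 then give infinitely many solutions that conserve mass, momentum and energy.

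It remains to prove (3). At the original shock $S_-<S_+$, so $S_-<\hat S$ for small $\delta$. The row vector $\omega=(-\partial_\rho\eta,-u,1)$ annihilates the derivatives of $G$ along $H$, and
$$\omega\,\partial_SG=\frac p{\gamma-1}(1,u).$$
So the calculation (19) now reads
$$0=\frac{\hat p\,(\hat u-\sigma_2)}{\gamma-1}(S^\sharp-\hat S)-\delta^4\sum_jc_j\big(\lambda_j(\hat U)-\sigma_2\big)+O(\delta^5).$$
Hence $\hat S<S^\sharp$.

Both new fronts move more slowly than the gas on their right, so the mass flux through each is positive. The function $S$ increases across each. Thus $\zeta(S)$ times the first row of $X^0$ has nonnegative divergence on both fronts. The same holds on all the classical waves. Filling the wedge adds the constant $\zeta(\hat S)$ times the first row of $Y^\epsilon$, which is divergence free. This proves (3).

### Lipschitz data

We use a focusing compression wave, as in [CDK]. Let $V$ be a centred $1$-rarefaction of small strength $\beta>0$, with left state $U_R$ and right state $U_L$. Then $V(1-t,-x)$ is a locally Lipschitz solution for $0\le t<1$, so it conserves every entropy. Its initial datum is Lipschitz and has total variation $O(\beta)$.

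At $t=1$ it reaches the Riemann datum $(U_L,U_R)$. For this datum $\bar\alpha_1=-\beta+O(\beta^2)<0$, so the classical solution contains a shock. Continue from $t=1$ with any of the solutions constructed above. Strong continuity in time ensures that the concatenation satisfies the equations and the entropy inequalities. This completes the proofs of Theorems 1 and 2. ∎
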